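\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Av}{\mathbb E}
\newcommand{\E}{\mathsf E}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Kl}{Kl}

\title{On products of large sets in $\SL(\F_p)$ below the quasirandomness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By quasirandomness, a set $A\subseteq \SL(\F_p)$ much larger than $p^{5/2}$ has a square that fills almost all of the group, and a fourth power that fills all of it. For the square, this exponent cannot be lowered over fields of odd square order. We show that over prime fields both statements hold once $|A|\ge p^{52/21+\eps}$, with no further assumption on $A$.

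The proof rests on a fourth moment bound for matrix coefficients. A large fourth moment is shown to force a large sixth moment, and hence a set of large energy in $\PGL(\F_p)$. This is ruled out by an explicit energy estimate, derived from point-line incidence theorems.
\end{abstract}

\section{Introduction and main results}

How large must a subset of a finite simple group be before a few copies of it multiply to the whole group? For $\SL$, the known answer comes from the fact that non-trivial representations have large dimension. Sarnak and Xue \cite{SX} used this fact to bound eigenvalues. Gowers \cite{Go} used it to answer a question of Babai and S\'os on product-free sets, and his argument was developed in \cite{NP,BNP}.

\begin{theorem}[Gowers; Babai, Nikolov, Pyber]\label{t:old}
Let $q$ be an odd prime power and $A\subseteq G=\SL(\F_q)$ be non-empty. Then $|A^2|\ge(1-O(q^5/|A|^2))|G|$. For $k\ge3$, if $|A|>|G|\bigl(\frac{q-1}2\bigr)^{-(k-2)/k}$, then $A^k=G$.
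\end{theorem}

So the threshold is $|G|^{8/9}$ for $A^3=G$. It is $|G|^{5/6}$ for $A^4=G$, and for $A^2$ to be almost all of $G$. It is natural to ask whether these exponents are the true ones over a prime field. Helfgott's theorem \cite{He} handles much smaller sets at the cost of many more factors, but to our knowledge neither exponent has been lowered. We show that $5/6$ is not the truth.

From now on $p$ is a large prime, $G=\SL(\F_p)$ and $\Gamma=\PGL(\F_p)$. The symbols $\ll,\gg$ hide absolute constants, and $\lesssim,\gtrsim$ also hide powers of $\log p$.

\begin{theorem}\label{t:main}
Let $0<\eps\le\frac1{42}$ and $p>p_0(\eps)$. If $A\subseteq G$ and $|A|\ge p^{\frac{52}{21}+\eps}$, then
\[
|A^2|\ge(1-O(p^{-\eps}))|G|\qquad\text{and}\qquad A^4=G .
\]
\end{theorem}

In terms of $|G|$, the exponent $\frac56$ becomes $\frac{52}{63}$. The Appendix shows that two features of the statement matter. First, the field must be taken into account: for odd $q$ there is $A\subseteq\SL(\F_{q^2})$ of size $(\frac12+o(1))q^5$ whose square misses about half of the group. Second, the two factors are the same set. A version for two different sets would break the square-root barrier for cliques in Paley graphs.

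Theorem \ref{t:main} is deduced from a spectral estimate. A \emph{Borel coset}, in $G$ or $\Gamma$, is a set $\{g:gx=y\}$ with $x,y\in\PP^1(\F_p)$. For a measure $\mu$ and a unitary representation $\rho$, put $\hat\mu(\rho)=\sum_g\mu(g)\rho(g)$.

\begin{theorem}\label{t:spec}
Let $\mu$ be the uniform probability measure on $A\subseteq G$, and let $\beta$ be the largest measure of a Borel coset. For every non-trivial irreducible representation $\rho$ of $G$,
\[
\|\hat\mu(\rho)\|^2\lesssim\beta+\Bigl(\frac{p^{10/7}}{|A|}\Bigr)^{1/2}.
\]
\end{theorem}

The bound behind Theorem \ref{t:old} is $O(p^2/|A|)$, and the second term above is smaller for $|A|<p^{18/7}$. Flattening in the style of Bourgain and Gamburd \cite{BG} is of little use here, as $A*A$ is already nearly flat. We stress that the exponent $\frac89$ for three factors is \emph{not} improved in this paper. To reach it by our route, one would need a number below $\frac43$ in place of $\frac{10}7$.

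\medskip
The strategy is taken from Rudnev and Shkredov \cite{RS}. They beat a threshold estimate by showing that, if it were sharp, a second and a third moment would be in a critical relation. This yields a set that fails to grow in the affine group, and incidence geometry inside the group forbids such sets. We apply this scheme to the function $|\langle\rho(g)u,u\rangle|^2$. The main new step is a lower bound for its third moment in terms of its second (Lemma \ref{l:six}).

Two other ideas are borrowed. Bounding triple products by expanding a four-fold invariant in two ways is due, for real groups, to Bernstein and Reznikov \cite{BR}; see also \cite{KMP}. Treating separately the sets that concentrate on cosets of point stabilisers follows work on alternating groups and groups of high rank \cite{Eb,KLM,EKL}.

\subsection*{More on energy}

We view $\Gamma$ as the complement of the quadric $\det=0$ in $\PP^3(\F_p)$. For $B\subseteq\Gamma$ let
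\[
\E(B)=|\{(a,b,c,d)\in B^4:a^{-1}b=c^{-1}d\}| .
\]
The role of growth is played by the following estimate.

\begin{theorem}\label{t:energy}
Let $B\subseteq\Gamma$ with $|B|\le p^2$. Suppose that no plane contains more than $b$ points of $B$, where $b\ge p$. Then
\[
\E(B)\ll b|B|^2+p^{1/2}|B|^{5/2}.
\]
\end{theorem}

An estimate of a similar shape for the affine group is due to Petridis, Roche-Newton, Rudnev and Warren \cite{PRRW}. Our proof uses the recent Szemer\'edi--Trotter theorems in positive characteristic \cite{Le,MX,Yu}. This is the step for which it is essential that $p$ is prime.

\section{Matrix coefficients}

\subsection{Background}

We use Plancherel's identity, and the following consequence of Schur orthogonality. If all constituents of a unitary representation $\pi$ of a finite group $K$ have dimension at least $D$, then
\begin{equation}\label{e:schur}
\sum_{g\in K}|\langle\pi(g)y,z\rangle|^2\le |K|\,\|y\|^2\|z\|^2/D .
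\end{equation}
Norms of functions on groups refer to counting measure, $\Av$ denotes an average, and $\chi$ is the Legendre symbol.

We recall the character tables; see \cite[\S5.2]{FH}. A maximal torus $T\subset\Gamma$ is split or non-split. Through the ratio of eigenvalues we identify it with $\F_p^*$ or with the norm-one subgroup of $\F_{p^2}^*$. For a character $\theta$ of $T$, the virtual character $R_\theta$ equals $1\pm p$ at the identity (plus in the split case), $1$ on other unipotent elements, $\theta(a)+\theta(a)^{-1}$ on conjugates of $a\in T\setminus\{1\}$, and $0$ elsewhere.

Put $\sgn=\chi\circ\det$. The irreducible characters of $\Gamma$ are $1$, $\sgn$, $\St$, $\sgn\cdot\St$, and $\pm R_\theta$ with $\theta^2\ne1$. They are real and bounded by $2$ off the identity. We have $R_1=1\pm\St$ and $\sgn\cdot R_\theta=R_{\theta\theta_0}$, where $\theta_0$ is the quadratic character of $T$. For $\Delta\in\F_p$ let
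\[
r_\theta(\Delta)=\sum_{a\in T:\ (a-1)^2/a=\Delta}\theta(a).
\]

Fix an irreducible unitary representation $(\rho,V)$ of $\GL(\F_p)$ of dimension $d\in\{p-1,p,p+1\}$. Every non-trivial irreducible representation of $G$ occurs in such a $V$. To $V$ corresponds a pair $(T,\theta)$. Here $\theta\ne1$ in the principal series and cuspidal cases, while $\theta=1$ and $T$ is split in the Steinberg case. For non-central $g\in G$ we have $\tr\rho(g)=\pm r_\theta(\tr g-2)$, with $1$ subtracted in the Steinberg case.

The group $\Gamma$ acts on $H=\End V$ by $\Ad(g)Y=\rho(g)Y\rho(g)^{-1}$, preserving $\langle Y,Z\rangle=\tr YZ^*$. Let $\Sigma$ be the sum of all irreducible characters of $\Gamma$ of degree greater than one. It equals $p^2-1$ at the identity, $-1$ on other unipotent elements, and $0$ elsewhere. Comparing values, the character of $H$ is $\Sigma+R_1+R_\theta$, or $\Sigma+1$ in the Steinberg case.

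Call an irreducible representation of dimension greater than one \emph{ordinary} if it occurs in neither $R_1$ nor $R_\theta$. Then
\[
H=H_0\oplus H_1\oplus H_2 .
\]
Here $H_2$ contains each ordinary representation exactly once, $H_0$ is the sum of the one-dimensional constituents, and $H_1$ is the rest, so $\dim H_1\ll p$. Let $P_0,P_1,P_2$ and $P_\pi$ (for ordinary $\pi$) be the orthogonal projections. By Schur's lemma $H_0$ is spanned by at most two unitary operators. Hence $\|P_0(uu^*)\|^2\ll1/p$ for unit $u\in V$.

For $x\in\PP^1(\F_p)$ let $U_x$ be the unipotent subgroup fixing $x$, and $Q_x$ the projection onto $U_x$-fixed vectors. If $x\ne y$, the product $U_x(U_y\setminus\{1\})U_x$ covers the complement in $G$ of the stabiliser $B_x$ exactly once. So in a representation without $G$-fixed vectors, $p^3Q_xQ_yQ_x=p^2Q_x-\sum_{g\in B_x}\rho(g)$. Therefore
\begin{equation}\label{e:QQ}
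\|Q_xQ_y\|^2\le2/p\qquad(x\ne y).
\end{equation}
On $V$, Schur's lemma also gives $\sum_xQ_x\le2I$.

Finally, for a unit vector $u\in V$ and a set $X$ of ordinary representations, put
\[
a_\pi(u)=\|P_\pi(uu^*)\|^2,\qquad M(u)=p\sum_{\pi\text{ ordinary}}a_\pi(u)^2,
\]
\[
w_X=\sum_{\pi\in X}P_\pi(uu^*),\qquad\zeta_X(g)=\langle\Ad(g)w_X,w_X\rangle .
\]
Note that $\sum_\pi a_\pi(u)\le1$ and that $w_X$ is Hermitian. The function $\zeta_X$ is real and positive definite.

\subsection{Lemmata}

The first lemma says that $H_1$ only sees Borel cosets. Let $J:\bigoplus_x\End(Q_xV)\to H$ be the summation map. Let $D_1$ be the sum of the constituents of its domain of dimension greater than one.

\begin{lemma}\label{l:exc}
(i) The image of $J$ is orthogonal to $H_2$, and $J(D_1)=H_1$. On $D_1$ we have $\|J^*J-I\|\ll p^{-1/2}$.

(ii) For unit $u,v\in V$ put $\zeta_{u,v}(g)=\langle\Ad(g)P_2(uu^*),vv^*\rangle$. Then
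\[
|\langle\rho(g)u,v\rangle|^2\le\sum_x\|Q_xu\|^2\|Q_{gx}v\|^2+\zeta_{u,v}(g)+e(g),
\]
where $\|e\|_\infty\ll1$ and $\|e\|_2^2\ll p$.
\end{lemma}

For ordinary $\pi$, take an orthonormal basis $\{F_i\}$ of $P_\pi H$ and set $\Psi_\pi(Y)=\sum_iF_iYF_i^*$. This operator on $H$ does not depend on the basis and commutes with $\Gamma$. It is self-adjoint, because $P_\pi H$ is closed under adjoints.

\begin{lemma}\label{l:cross}
We have $\|\Psi_\pi\|\ll1$ on $H_0$ and $\|\Psi_\pi\|\ll p^{-1/2}$ on $H_1\oplus H_2$. In particular $a_\pi(u)=\langle\Psi_\pi(uu^*),uu^*\rangle\ll p^{-1/2}$.
\end{lemma}

This gives the threshold estimate $M(u)\ll p^{1/2}$. The next lemma shows that near the threshold, the second and third moments are in a critical relation. In it and the following lemma, $n=|X|\ge1$ and $\eta=\|w_X\|^2=\sum_{\pi\in X}a_\pi(u)$.

\begin{lemma}\label{l:six}
$\displaystyle\sum_{g\in\Gamma}\zeta_X(g)^2\,|\langle\rho(g)u,u\rangle|^2\gg\frac{p^3\eta^6}{n^3+p^{1/2}n^2}$.
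\end{lemma}

\begin{lemma}\label{l:borel}
The sum of $\zeta_X^2$ over any Borel coset is $O(p\eta^2+n)$.
\end{lemma}

The opposing inequality comes from Theorem \ref{t:energy} and is proved in Section \ref{s:energy}.

\begin{lemma}\label{l:three}
Let $f$ be a real positive definite function on $\Gamma$ with $f(1)\le1$. Suppose that $\|f\|_2^2\le pL$, where $1\le L\le p^{3/5}$, and that the sum of $f^2$ over each Borel coset is $O(p)$. Then $\|f\|_3^3\lesssim pL^{2/3}$.
\end{lemma}

Together these take us below the threshold.

\begin{lemma}[Main lemma]\label{l:main}
For every unit $u\in V$ we have $M(u)\lesssim p^{3/7}$.
\end{lemma}

\subsection{Proofs}

We first derive the main lemma and Theorems \ref{t:spec} and \ref{t:main}, and then return to Lemmata \ref{l:exc}--\ref{l:borel}.

\subsection*{Proof of Lemma \ref{l:main}}

Suppose $M=M(u)\ge p^{3/7}$. The terms with $a_\pi\le1/p$ contribute at most $1$ to $M$. So there is a set $X$, on which the $a_\pi$ agree up to a factor of $2$, with
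\[
M\lesssim p\eta^2/n\le M .
\]
Lemma \ref{l:cross} gives $\eta\ll np^{-1/2}$. Hence $n\gtrsim M$ and $\eta\gtrsim Mp^{-1/2}$.

Put $\xi=\zeta_X/\eta$ and $\zeta=\zeta_{u,u}$. By Schur orthogonality $\|\xi\|_2^2\ll p^2/n$ and $\|\zeta\|_2^2\ll pM$. Here $p/n\lesssim p^{4/7}$ and $M\ll p^{1/2}$. By Lemma \ref{l:borel}, the sums of $\xi^2$ and of $\zeta^2$ over a Borel coset are $O(p)$. So Lemma \ref{l:three} applies to both functions. Since $p/n\le M/\eta^2$, it gives
\[
\|\xi\|_3^3\lesssim p(M/\eta^2)^{2/3},\qquad\|\zeta\|_3^3\lesssim pM^{2/3}.
\]
Lemma \ref{l:exc}(ii) and H\"older's inequality now yield
\[
\sum_g\xi(g)^2|\langle\rho(g)u,u\rangle|^2\ll p+\|\xi\|_3^2\bigl(\|\zeta\|_3+\|e\|_3\bigr)\lesssim pM^{2/3}\eta^{-8/9}.
\]
By Lemma \ref{l:six}, the left-hand side is $\gtrsim\min\{M^3/\eta^2,\ p^{1/2}M^2\}$.

If the first term is the smaller, then $M^{7/3}\lesssim p\eta^{10/9}\le p$, as required. Otherwise $M^{4/3}\eta^{8/9}\lesssim p^{1/2}$. With $\eta\gtrsim Mp^{-1/2}$ this gives $M\lesssim p^{17/40}$, and $\frac{17}{40}<\frac37$. \qed

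\subsection*{Proof of Theorem \ref{t:spec}}

Realise the representation inside some $V$, and choose unit vectors with $\|\hat\mu(\rho)\|=|\langle\hat\mu(\rho)u,v\rangle|$. The map $G\to\Gamma$ is at most two-to-one. So by Cauchy--Schwarz and Lemma \ref{l:exc}(ii),
\[
\|\hat\mu(\rho)\|^2\le\sum_g\mu(g)|\langle\rho(g)u,v\rangle|^2\ll\beta+|A|^{-1/2}\bigl(\|\zeta_{u,v}\|_2+\|e\|_2\bigr).
\]
By Schur orthogonality and Lemma \ref{l:main},
\[
\|\zeta_{u,v}\|_2^2=\sum_\pi\frac{|\Gamma|}{\dim\pi}\,a_\pi(u)a_\pi(v)\ll p\sqrt{M(u)M(v)}\lesssim p^{10/7}. \qed
\]

\subsection*{Proof of Theorem \ref{t:main}}

It suffices to prove the first claim, since a set of more than $|G|/2$ elements has square $G$. For a family of operators $S(\rho)$, indexed by the non-trivial irreducible representations of $G$, write
\[
[S]^2=\sum_\rho\dim\rho\,\|S(\rho)\|_{\HS}^2 .
\]
If $\nu,\nu'$ are probability measures on $A$, then Plancherel and Cauchy--Schwarz give $|A^2|\ge|G|/(1+[\hat\nu\hat\nu']^2)$. So we seek $\nu,\nu'$ with $[\hat\nu\hat\nu']^2\ll p^{-\eps}$.

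We may assume $|A|=\lceil p^{52/21+\eps}\rceil$. Put $\varrho=p^{-1/21+\eps}$. As long as some Borel coset contains at least $\varrho p^2$ of the remaining points of $A$, remove these points as one \emph{piece}. Let $A'$ be what is left at the end.

\medskip
{\sf Case (i): $|A'|\ge|A|/2$.} Let $\nu=\nu'$ be uniform on $A'$. Then $[\hat\nu]^2\ll p^3/|A|$, and Theorem \ref{t:spec} gives
\[
[\hat\nu\hat\nu]^2\lesssim\frac{p^3}{|A|}\Bigl(\frac{\varrho p^2}{|A|}+\frac{p^{5/7}}{|A|^{1/2}}\Bigr)\ll p^{-\eps}+p^{-3\eps/2}.
\]
As the proof of Theorem \ref{t:spec} shows, only the second term carries logarithms, and they are absorbed for large $p$.

\medskip
{\sf Case (ii): $|A'|<|A|/2$.} Now there are $\gg p^{10/21}$ disjoint pieces, lying in distinct cosets $\{g:gx=y\}$. View the pairs $(x,y)$ as edges of a bipartite graph. This graph contains a star or a matching with $\gg p^{5/21}$ edges.

Hence there are two families of pieces, with labels $(x_i,y_i)$ and $(x_j',y_j')$ for $1\le i,j\le m$, where $p^{5/21}\ll m\le p^{1/2}$, such that
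\begin{itemize}
\item[(a)] $x_i\ne y_j'$ for all $i,j$;
\item[(b)] the $y_i$ are distinct, or the $x_j'$ are distinct.
\end{itemize}
For a star, delete the edge with $x=y$, if present, and use the same family twice. For a matching, take a third of the edges as the second family, and choose the first among the edges that satisfy (a).

Let $\mu_i$ be uniform on the $i$th piece of the first family, and let $\nu$ be the average of the $\mu_i$. Write $\hat\mu_i=S_i+N_i$, where $S_i=\hat\mu_iQ_{x_i}=Q_{y_i}S_iQ_{x_i}$. Let $S,N$ be the averages of the $S_i,N_i$. Primes denote the same objects for the second family. Since the pieces are disjoint, $[\hat\nu']^2\ll p/(m\varrho)$.

Translate $\mu_i$ to the subgroup $B_{x_i}$ and apply Plancherel there. On the kernel of $Q_{x_i}$, the constituents have dimension $(p-1)/2$. On its range they are characters, and each occurs at most twice as $\rho$ varies. Hence
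\[
\|N_i(\rho)\|^2\ll\frac1{\varrho p},\qquad[S_i]^2\ll\frac p\varrho .
\]
The same holds for the second family.

By \eqref{e:QQ}, two families of operators of the form $Q_yYQ_x$ with different labels $(x,y)$ have normalised inner product $O(p^{-1/2})$. Therefore $[S]^2\ll p/(m\varrho)$.

By (a) and \eqref{e:QQ} we have $[S_iS_j']^2\ll1/\varrho$. The product $S_iS_j'$ has label $(x_j',y_i)$, and by (b) each label is shared by at most $m$ of the $m^2$ products. Therefore $[SS']^2\ll1/(m\varrho)$.

Finally $\hat\nu\hat\nu'=N\hat\nu'+SN'+SS'$, so $[\hat\nu\hat\nu']^2\ll1/(m\varrho^2)\ll p^{-1/7}$. \qed

\subsection*{Proof of Lemma \ref{l:exc}}

The domain of $J$ has character $2R_1+2R_\theta$ in the principal series case and $R_1$ in the Steinberg case. It is zero in the cuspidal case. In each case it has no ordinary constituent, and $D_1\cong H_1$.

The diagonal blocks of $J^*J-I$ vanish. By \eqref{e:QQ}, the other blocks have bounded size and norm $O(1/p)$. So $\|J^*J-I\|_{\HS}\ll1$. This operator commutes with $\Gamma$, so on $D_1$ each eigenvalue has multiplicity at least $p-1$. Its norm there is therefore $O(p^{-1/2})$. In particular $J$ is injective on $D_1$, which proves (i).

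Put $\mathcal Q=JJ^*$, so that $\mathcal QY=\sum_xQ_xYQ_x$. Then $\|\mathcal Q\|\ll1$, $\mathcal QP_2=0$ and $\|\mathcal QP_1-P_1\|\ll p^{-1/2}$. Split
\[
|\langle\rho(g)u,v\rangle|^2=\langle\Ad(g)uu^*,vv^*\rangle
\]
according to $H_0,H_1,H_2$. The first part is $O(1/p)$ and the last is $\zeta_{u,v}$.

In the middle part, replace $P_1$ by $\mathcal QP_1$ on both sides. The error is bounded, and by \eqref{e:schur} its squared norm is $O(p)$. Then replace $\mathcal QP_1$ by $\mathcal Q$, at a pointwise cost $O(1/p)$. What remains is
\[
\langle\Ad(g)\mathcal Q(uu^*),\mathcal Q(vv^*)\rangle=\sum_{x,y}|\langle\rho(g)Q_xu,Q_yv\rangle|^2 .
\]
By \eqref{e:QQ}, the terms with $y\ne gx$ add up to $O(1/p)$. The terms with $y=gx$ give the sum in (ii). \qed

\subsection*{Proof of Lemma \ref{l:cross}}

Write $d_\pi=\dim\pi$. By Schur's lemma $\Psi_\pi(I)=(d_\pi/d)I$, so $\Psi_\pi$ maps unitary operators to operators of norm at most $d_\pi/d$. This settles $H_0$.

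For $H_1$, consider the matrix of $J^*\Psi_\pi J$ in bases $e_1e_2^*$, where $e_1,e_2$ run through orthonormal bases of the spaces $Q_xV$. Each entry in the block $(x,y)$ is at most
\[
\kappa_{xy}=\sum_i\|Q_yF_iQ_x\|_{\HS}^2 .
\]
By Lemma \ref{l:exc}(i), $\kappa_{xx}=0$. The other $\kappa_{xy}$ are equal by double transitivity, and their sum is at most $4d_\pi$. So they are $O(1/p)$, and $\|J^*\Psi_\pi J\|_{\HS}\ll1$. As before, the norm on $D_1$ is then $O(p^{-1/2})$, and Lemma \ref{l:exc}(i) settles $H_1$.

It remains to bound the scalar $W$ by which $\Psi_\pi$ acts on an ordinary $\tau$. We express it through Kloosterman sums.

\medskip
{\sf Step 1: a sum over commutators.} Let $\mathcal R$ be the linear map on operators on $H$ that sends $Y\mapsto\langle Y,F'\rangle F$ to $Y\mapsto FYF'^*$. It transposes two of the four matrix indices. So it is an involution, and it is unitary for the Hilbert--Schmidt inner product. By definition $\Psi_\pi=\mathcal RP_\pi$.

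We have $P_\pi=\pm d_\pi\Av_gR_{\theta_1}(g)\Ad(g)$ with $\theta_1\ne1$. If $\pi=\sgn\cdot\St$, we take $\theta_1$ split and quadratic; then $\theta$ is not quadratic, and $\sgn$ does not occur in $H$. Define $\theta_2$ from $\tau$ in the same way. From $d_\tau W=\tr(\Psi_\pi P_\tau)$ we get
\begin{equation}\label{e:comm}
W=\pm d_\pi\,\Av_{g,h\in\Gamma}\,R_{\theta_1}(g)R_{\theta_2}(h)\tr\rho(hgh^{-1}g^{-1}).
\end{equation}
The $R_{\theta_i}$ have mean zero, so the constant in the Steinberg character may be dropped.

\medskip
{\sf Step 2: counting pairs.} Lift $g,h$ to matrices $s+Z$ and $t+Z'$, with $s,t$ scalar and $Z,Z'$ traceless. Let $\alpha,\alpha'$ and $\gamma$ be the diagonal and off-diagonal Gram entries of $Z,Z'$ for the ternary form $-\det$. Put $D=s^2-\alpha$ and $D'=t^2-\alpha'$, and
\[
\Delta_1=\frac{4\alpha}D,\qquad\Delta_2=\frac{4\alpha'}{D'},\qquad\Delta_3=\tr(hgh^{-1}g^{-1})-2=\frac{4(\gamma^2-\alpha\alpha')}{DD'} .
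\]

If $Z,Z'$ are dependent, the commutator is $1$. The sum of $R_{\theta_1}(g)R_{\theta_2}(h)$ over such pairs in $\Gamma^2$ is $O(p^3)$. Indeed, pairs with $g=1$ or $h=1$ give $O(p^2)$ in total. The non-identity elements of each torus give $O(1)$, and those of each unipotent subgroup give $O(p^2)$. The commutator is $-1$ for only $O(p^3)$ pairs. So central commutators affect $W$ by $O(1/p)$.

By Witt's theorem, a non-singular Gram matrix comes from exactly $|\Gamma|$ pairs $(Z,Z')$. A Gram matrix $c(\lambda^2,\lambda\lambda',\lambda'^2)$ of rank one comes from $(1+\chi(c))|\Gamma|$ independent pairs, as one sees by counting in the $p+1$ tangent planes. The zero matrix comes from none.

We may replace all these counts by $|\Gamma|$. Indeed, $\Delta_3=0$ in the singular cases. For fixed $c$, up to the terms with $\lambda=\lambda'=0$, the correction factors into a sum over $(s,\lambda)$ and a sum over $(t,\lambda')$. Each of these is $p-1$ times a sum over a torus, so it is $O(p)$. The total effect on $W$ is $O(p^{-2})$.

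For given $\Delta_3$ there are $1+\chi(DD')\chi(\Delta_1\Delta_2+4\Delta_3)$ values of $\gamma$. The sum of $R_{\theta_1}$ over the pairs $(s,\alpha)$ with given $\Delta_1$ is $(p-1)r_{\theta_1}(\Delta_1)$. Since $\sum_\Delta r_{\theta_1}(\Delta)=0$, the term $1$ contributes nothing. Also $\chi(D)=\sgn(g)$. So with $\theta_i'=\theta_i\theta_0$,
\[
W=\pm\frac{d_\pi}{|\Gamma|}S+O(1/p),\qquad
S=\sum_{\Delta_1,\Delta_2,\Delta_3}r_{\theta_1'}(\Delta_1)r_{\theta_2'}(\Delta_2)r_\theta(\Delta_3)\chi(\Delta_1\Delta_2+4\Delta_3).
\]
We must show that $S\ll p^{3/2}$.

\medskip
{\sf Step 3: Gauss sums.} For a character $\psi$ of $\F_p^*$ let $\hat r_\theta(\psi)=\sum_{\Delta\ne0}r_\theta(\Delta)\psi(\Delta)$. Then $\hat r_\theta(1)=O(1)$ unless $\theta=1$, and $\hat r_\theta(\chi)=O(1)$ unless $\theta=\theta_0$.

If $\theta$ is quadratic, then neither $\theta_1$ nor $\theta_2$ is. So the terms of $S$ with some $\Delta_i=0$ give $O(p)$. Expanding $\chi(1+\Delta_1\Delta_2/4\Delta_3)$ in characters, and discarding $\psi=1,\chi$ for the same reason, we get
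\[
S=\frac1{p-1}\sum_{\psi^2\ne1}\psi(-4)\,\mathrm{Jac}(\psi,\chi)\,\hat r_{\theta_1'}(\bar\psi)\,\hat r_{\theta_2'}(\bar\psi)\,\hat r_\theta(\psi\chi)+O(p),
\]
where $\mathrm{Jac}$ is the Jacobi sum.

Write $T=K^*/\F_p^*$, where $K$ is $\F_p\times\F_p$ or $\F_{p^2}$, with norm $N$. Put $\Theta(z)=\theta(z/\bar z)$, and define $K_i,\Theta_i$ from $\theta_i$ likewise. Let $\mathfrak g_K$ and $\mathfrak g$ denote Gauss sums over $K$ and $\F_p$. Splitting $\mathfrak g_K$ along cosets of $\F_p^*$ gives, for $\psi^2\ne1$,
\[
\hat r_\theta(\psi)=\theta(-1)\psi(-1)\,\mathfrak g_K(\Theta\cdot\bar\psi\circ N)/\mathfrak g(\bar\psi^2).
\]
Insert this, use $\mathrm{Jac}(\psi,\chi)=\mathfrak g(\psi)\mathfrak g(\chi)/\mathfrak g(\psi\chi)$ and $\mathfrak g(\psi)\mathfrak g(\psi\chi)=\bar\psi(4)\mathfrak g(\psi^2)\mathfrak g(\chi)$, and replace $\psi$ by $\psi\chi$. Restoring the two missing characters costs $O(p)$. Thus
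\begin{align*}
S&=\frac{\pm1}{p^2(p-1)}\sum_\psi\mathfrak g_{K_1}(\Theta_1\cdot\psi\circ N)\,\mathfrak g_{K_2}(\Theta_2\cdot\psi\circ N)\,\mathfrak g_K(\Theta\cdot\bar\psi\circ N)\,\mathfrak g(\bar\psi)^2+O(p)\\
&=\pm p^{-2}\sum_{x\ne0}\Kl_1(x)\Kl_2(x)+O(p).
\end{align*}
Here $\Kl_i(x)=\sum_{Nz=x}\Omega_i(z)e^{2\pi i\Tr z/p}$. For $i=1$ the sum is over $K_1\times K_2$, with $\Omega_1=(\Theta_1,\Theta_2)$. For $i=2$ it is over $K\times\F_p\times\F_p$, with $\Omega_2=(\Theta,1,1)$.

\medskip
{\sf Step 4: cancellation.} We use the following facts from \cite[Theorems 4.1.1, 7.4.1 and \S8.8]{Ka}. Up to sign, each $\Kl_i$ is the trace function of a lisse, geometrically irreducible sheaf on $\mathbb G_m$, of rank $4$ and pure of weight $3$. Its slopes at infinity are all $\frac14$. It is tame at $0$, with local characters $\{\theta_1^{\pm1},\theta_2^{\pm1}\}$ and $\{\theta^{\pm1},1,1\}$ respectively.

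Characters coming from different types of tori can coincide only if their order is at most $2$. Since $\pi$ is ordinary, $\theta_1$ is therefore not among $1,\theta^{\pm1}$. So the two sheaves are not geometrically dual. Their tensor product has $H_c^2=0$ and $\dim H_c^1\le4$. By Deligne's theorem \cite{De}, $\sum_x\Kl_1(x)\Kl_2(x)\ll p^{7/2}$. Hence $S\ll p^{3/2}$. \qed

\subsection*{Proof of Lemma \ref{l:six}}

Write $w=w_X$ and $\Psi=\sum_{\pi\in X}\Psi_\pi$. Let $\{F_i\}$ be an orthonormal basis of $H_X=\bigoplus_{\pi\in X}P_\pi H$. The operator $m=\Psi(uu^*)$ on $V$ is positive semidefinite, and
\[
mu=\sum_i\langle uu^*,F_i\rangle F_iu=wu,\qquad\langle mu,u\rangle=\eta .
\]
Therefore, by Jensen's inequality,
\[
\tr(wmw)\ge\langle mwu,wu\rangle=\langle m^3u,u\rangle\ge\eta^3 .
\]

The form $\Lambda(Y_1,Y_2,Y_3)=\tr(Y_1\Psi(Y_3)Y_2)$ on $H_X\otimes H_X\otimes H$ is $\Gamma$-invariant. So its value at $w\otimes w\otimes uu^*$ equals its value at the $\Gamma$-average of this tensor. Cauchy--Schwarz gives
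\[
\eta^6\le\|\Lambda\|^2\;\Av_g\,\zeta_X(g)^2|\langle\rho(g)u,u\rangle|^2 .
\]
It remains to show that $\|\Lambda\|^2=\sum_{i,j}\|\Psi(F_jF_i)\|^2\ll n^3+p^{1/2}n^2$.

For an orthogonal projection $P'$ in $H$ put $\nu(P')=\sum_{i,j}\|P'(F_jF_i)\|^2$. By Schur's lemma $\sum_iF_i^*F_i=(\dim H_X/d)I$. Bessel's inequality in $j$ then gives $\nu(P')\ll n\operatorname{rank}P'$. By Lemma \ref{l:cross}, the space $H_0$ contributes $O(n^2\cdot n)$ to $\|\Lambda\|^2$, and $H_1$ contributes $O(n^2p^{-1}\cdot np)$. Both are $O(n^3)$.

Let $\Psi$ act on an ordinary $\tau$ by the scalar $c_\tau$. Since $\mathcal R$ is unitary, $\tr\Psi^2=\dim H_X\ll pn$. Hence $\sum_\tau c_\tau^2\ll n$. Also $\mathcal R(\Psi^2)$ is the operator $Y\mapsto\sum_{i,j}\langle Y,F_jF_i\rangle F_jF_i$, so
\[
\nu(P_\tau)=\langle\mathcal R(\Psi^2),P_\tau\rangle_{\HS}=\tr(\Psi^2\Psi_\tau)\ll n^2+p^{-1/2}\cdot pn .
\]
Here we applied Lemma \ref{l:cross} on $H_0$ and on its complement separately. Thus $H_2$ contributes $\sum_\tau c_\tau^2\nu(P_\tau)\ll n^3+p^{1/2}n^2$. \qed

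\subsection*{Proof of Lemma \ref{l:borel}}

On a Borel coset, $\zeta_X$ has the form $b\mapsto\langle\Ad(b)w,w'\rangle$. Here $b$ runs through the stabiliser in $\Gamma$ of a point $x$, and $w,w'$ are the vectors $w_X$ for $u$ and for a translate of $u$. The stabiliser is the affine group of $\F_p$. The parts of $w,w'$ orthogonal to the $U_x$-fixed vectors lie in a multiple of its $(p-1)$-dimensional representation. By \eqref{e:schur} they contribute $O(p\eta^2)$.

The $U_x$-fixed part of $H_X$ is a sum of at most $2n$ characters $\psi$ of the torus. Each non-trivial character of $U_x$ occurs once in $V$; let $\Pi_t$, $t\in\F_p^*$, be the corresponding projections. The $U_x$-fixed part of $H$ is spanned by these and by $\End(Q_xV)$, and the latter space is orthogonal to $H_X$.

So each $\psi$-eigenspace is spanned by an operator $\sum_t\psi^{\pm1}(t)\Pi_t$. It has operator norm $1$ and squared Hilbert--Schmidt norm $p-1$. Hence the components of $w$ and $w'$ along it have squared norm at most $1/(p-1)$. By orthogonality of characters, these components contribute $O(p^2\cdot n\cdot p^{-2})=O(n)$. \qed

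\section{Energy in $\PGL(\F_p)$}\label{s:energy}

\subsection{Incidence theorems}

Let $I$ be the number of incidences between $r$ points and $l$ lines in the plane over a field of characteristic $p$. Lewko \cite[Theorem 1]{Le} proved that
\begin{equation}\label{e:Le}
I\le3(rl)^{2/3}+r+l+2rl/p .
\end{equation}
A similar bound was found independently by Miao and Xie \cite{MX}. Yu \cite{Yu} showed that if $r\le l$ and $p^{2j-2}\le l<p^{2j}$, then $I\ll p^{j-1}r+l+(rl)^{2/3}+rl/p^j$. Taking $j=2$, and using \eqref{e:Le} when $l<p^2$, we obtain
\begin{equation}\label{e:Yu}
I\ll pr+l+(rl)^{2/3}\qquad(r\le p^2,\ l<p^4).
\end{equation}
We need the following version of Beck's theorem \cite{Be} in three dimensions.

\begin{lemma}\label{l:beck}
There is an absolute constant $C$ with the following property. Let $Z\subseteq\PP^3(\F_p)$ have at most $b$ points in any plane, where $b\ge p$, and let $Cb\le|Z|\le p^2$. Then at least half of the pairs of distinct points of $Z$ span lines with at most $C$ points of $Z$.
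\end{lemma}

\begin{proof}
Let $r=|Z|$, and let $k$ exceed a large constant. Call a line \emph{rich} if it contains at least $k$ and fewer than $2k$ points of $Z$. Let $\Pi_k$ be the number of pairs on rich lines.

Suppose $k<8b/p$. Project generically to a plane over $\overline{\F}_p$. By \eqref{e:Yu} there are $O(pr/k+r^2/k^3)$ rich lines. So $\Pi_k\ll kpr+r^2/k$.

Suppose $k\ge8b/p$, and consider a plane containing $\lambda\ge2$ rich lines. Let $\ell_0$ be a line in this plane with the most points of $Z$. Let $n\ge k-1$ be the number of points of $Z$ in the plane but off $\ell_0$. Each rich line other than $\ell_0$ contains at least $k-1$ of these points. Since $2n/p\le k/4$, estimate \eqref{e:Le} gives $\lambda\ll n^2/k^3+n/k$.

Each point lies on $O(n/k)$ rich lines of the plane. So each rich line meets $O(n)$ of the others at points of $Z$. The number of pairs of rich lines in the plane that meet in $Z$ is therefore
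\[
\ll\lambda\min\{\lambda,n\}\ll n^3/k^3,
\]
as one sees by taking $n\ge k^2$ and $n<k^2$ in turn. By the choice of $\ell_0$, the plane contains at least $n^2(n-1)$ ordered non-collinear triples.

Let $m(z)$ be the number of rich lines through $z\in Z$. Summing over planes gives $\sum_zm(z)(m(z)-1)\ll r^3/k^3$. By Cauchy--Schwarz $\sum_zm(z)\ll r^2k^{-3/2}+r$. Hence $\Pi_k\ll r^2k^{-1/2}+rk$.

Now sum over dyadic $k$ between $C$ and $p+1$. The total is $O(r^2C^{-1/2}+rb)$, which is small compared with $r^2$ if $C$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{t:energy}}

Let $N=|B|$. For $x,y\in B$ put $Z_{x,y}=\{a\in B:xa^{-1}y\in B\}$. Then $\E(B)=\sum_{x,y}|Z_{x,y}|$.

For a conjugacy class $\mathcal C\ne\{1\}$ let $D_{\mathcal C}$ count the pairs $a,a'\in B$ with $a^{-1}a'\in\mathcal C$. Convolution with $\mathcal C$ has eigenvalues $O(p^2)$ on the two linear characters and $O(p)$ elsewhere. So $D_{\mathcal C}\ll N^2/p+pN\ll pN$, and
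\[
\mathcal T:=\sum_{\mathcal C\ne\{1\}}D_{\mathcal C}^2\ll pN^3 .
\]
For $w\ne1$, let $C_w$ be the set of invertible points on the line through $1$ and $w$. It is an abelian subgroup of index at most $2$ in the centraliser of $w$.

Consider pairs $\lambda=(\ell,\varphi)$, where $\ell$ is a line meeting $\Gamma$, and $\varphi$ is the restriction to $\ell\cap\Gamma$ of a map $a\mapsto xa^{-1}y$ with $x,y\in B$. Let $m(\lambda)$ be the number of pairs $(x,y)$ that induce $\lambda$. Let $k(\lambda)=|\ell\cap Z_{x,y}|$, which is the same for all these pairs. We claim that
\begin{equation}\label{e:km}
\sum_\lambda k(\lambda)(k(\lambda)-1)\le2\mathcal T,\qquad\sum_\lambda m(\lambda)(m(\lambda)-1)\le2\mathcal T .
\end{equation}

For the first bound, take distinct $a,a'\in\ell\cap Z_{x,y}$, with images $c,c'\in B$, and put $w=a^{-1}a'$. Then $cc'^{-1}=xwx^{-1}$, so $(a,a',c,c')$ is one of $\mathcal T$ quadruples. It determines $\ell\cap\Gamma=aC_w$, and it determines $x$ up to the centraliser of $w$. Since $\varphi(at)=xt^{-1}x^{-1}c$ for $t\in C_w$, there are at most two choices of $\varphi$.

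For the second, let distinct pairs $(x,y)$ and $(x',y')$ induce $\lambda$. Then $x'^{-1}x=a^{-1}(y'y^{-1})a$ for all $a\in\ell\cap\Gamma$. So $x'^{-1}x$ and $y'y^{-1}$ are conjugate and different from $1$. Moreover $\ell\cap\Gamma$ lies in a fixed coset of a centraliser, which leaves at most two lines. This proves \eqref{e:km}.

Apply Lemma \ref{l:beck} to each $Z_{x,y}$ with at least $Cb$ points. Using $m\le1+m(m-1)$ and \eqref{e:km}, we get
\[
\sum_{|Z_{x,y}|\ge Cb}|Z_{x,y}|^2\ll\sum_{2\le k(\lambda)\le C}m(\lambda)\ll\mathcal T .
\]
By Cauchy--Schwarz, $\E(B)\ll bN^2+N\mathcal T^{1/2}\ll bN^2+p^{1/2}N^{5/2}$. \qed

\subsection{Proof of Lemma \ref{l:three}}

Points with $|f|\le1/p$ contribute $O(1)$ to $\|f\|_3^3$. Let $B$ be a set on which $f$ has constant sign and $\sigma<|f|\le2\sigma$, where $\sigma\le1$, and put $N=|B|$. By dyadic decomposition it suffices to prove that $N\sigma^3\ll pL^{2/3}$.

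We have $N\sigma^2\le pL$. If $N>p^2$, then $\sigma^2\le L/p$. So $N\sigma^3\le p^{1/2}L^{3/2}\le pL^{2/3}$, because $L\le p^{3/5}$. Assume from now on that $N\le p^2$.

Since $f$ is positive definite and $f(1)\le1$, every $B'\subseteq B$ satisfies $\sum_{a,a'\in B'}f(a^{-1}a')\ge\sigma^2|B'|^2$. By Cauchy--Schwarz,
\begin{equation}\label{e:lev}
\sigma^4|B'|^4\le pL\,\E(B').
\end{equation}

Let $B'$ be the intersection of $B$ with a plane $\tr(hg)=0$, and $n=|B'|$. If $h$ is singular, the plane meets $\Gamma$ in a Borel coset, so $n\ll p\sigma^{-2}$.

If $h$ is invertible, then $hB'$ consists of traceless matrices and has the same energy as $B'$. For distinct traceless $j,j'$, the traceless part of $jj'$ is $\frac12(jj'-j'j)$, and it determines the line through $j$ and $j'$. So $\E(B')\le n^2+\sum_\ell k_\ell^3$, where $k_\ell$ counts the points of $hB'$ on a line $\ell$ of that plane.

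Counting pairs gives $\sum_\ell(k_\ell-\bar k)^2\le pn$, where the mean $\bar k$ is $O(n/p)$. Since $k_\ell\le p+1$, we get $\E(B')\ll n^3/p+p^2n$. By \eqref{e:lev}, $n\ll L\sigma^{-4}+pL^{1/3}\sigma^{-4/3}$.

So Theorem \ref{t:energy} applies with $b\ll p\sigma^{-2}+L\sigma^{-4}+pL^{1/3}\sigma^{-4/3}$. Combining it with \eqref{e:lev} for $B'=B$, one of the following holds:
\[
N\sigma^3\ll pL^{1/2},\qquad N\sigma^{8/3}\ll pL^{2/3},\qquad N\sigma^4\ll p^{1/2}L .
\]
The first two suffice. The third, together with $N\sigma^2\le pL$, gives $N\sigma^3\ll p^{3/4}L\le pL^{2/3}$. \qed

\section*{Appendix}

We give the two examples mentioned after Theorem \ref{t:main}.

\medskip
{\sf Fields of square order.} Let $q$ be odd. Let $\Tr,N:\F_{q^2}\to\F_q$ be the trace and norm, and let $\chi$ be the quadratic character of $\F_q$. To $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(\F_{q^2})$ with $c\ne0$ attach the binary form over $\F_q$
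\[
f_g(x,y)=\Tr\frac{ax^2-2xy+dy^2}c .
\]
Let $A$ consist of those $g$ for which $f_g=\alpha(x-\lambda y)^2$, with $\lambda\in\F_q$ and $\chi(\alpha N(c))=1$. As $a/c$, $d/c$ and $c$ are independent coordinates, $|A|=(\frac12+o(1))q^5$.

Let $g_1,g_2\in A$ and $g_3=g_1g_2$. Suppose that $c_3\ne0$ and that $f_{g_3}$ is non-degenerate. Completing the square in $y$ gives
\[
f_{g_1}(x,y)+f_{g_2}(y,z)-f_{g_3}(x,z)=\Tr\frac{(c_3y-c_2x-c_1z)^2}{c_1c_2c_3}.
\]
The left-hand side is the restriction to a hyperplane of the non-degenerate form $\alpha_1s^2+\alpha_2t^2-f_{g_3}(x,z)$, so its rank is at least $2$. The right-hand side has rank at most $2$. So the quaternary form is the sum of a hyperbolic plane and the form $\Tr(w^2/c_1c_2c_3)$ on $\F_{q^2}$.

The determinant of the last form is a non-square times $N(c_1c_2c_3)$. Comparing determinants gives $\chi(-N(c_3)\det f_{g_3})=-1$. But this character equals $+1$ on a proportion $\frac12+o(1)$ of the group. Hence $|A^2|\le(\frac12+o(1))|\SL(\F_{q^2})|$.

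\medskip
{\sf Two different sets.} Suppose that $s-s'$ is a non-zero square for all $s\in S$ and $s'\in S'$, where $S,S'\subseteq\F_p$. Let $A(S)$ be the set of $g\in G$ whose first column is $\lambda(s,1)$, with $s\in S$ and $\lambda$ a non-zero square. It has $\frac12p(p-1)|S|$ elements.

For $g\in A(S)$ and $g'\in A(S')$, the lower left entry of $g^{-1}g'$ is $\lambda\lambda'(s-s')$, a square. So $A(S)^{-1}A(S')$ misses about half of $G$. A version of Theorem \ref{t:main} for two different sets would thus force $\min\{|S|,|S'|\}\ll p^{1/2-c}$ for some $c>0$. The known bounds have order $p^{1/2}$; see \cite{HP}.

\begin{thebibliography}{99}
\bibitem{BNP} L. Babai, N. Nikolov, L. Pyber, \emph{Product growth and mixing in finite groups}, Proc. SODA 2008, 248--257.
\bibitem{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H os in combinatorial geometry}, Combinatorica 3 (1983).
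\bibitem{BR} J. Bernstein, A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).
\bibitem{BG} J. Bourgain, A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL(\F_p)$}, Ann. of Math. 167 (2008).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{Eb} S. Eberhard, \emph{Product mixing in the alternating group}, Discrete Analysis (2016).
\bibitem{EKL} S. Evra, G. Kindler, N. Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, preprint, 2024.
\bibitem{FH} W. Fulton, J. Harris, \emph{Representation Theory: A First Course}, Springer, 1991.
\bibitem{Go} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).
\bibitem{HP} B. Hanson, G. Petridis, \emph{Refined estimates concerning sumsets contained in the roots of unity}, Proc. London Math. Soc. 122 (2021).
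\bibitem{He} H. A. Helfgott, \emph{Growth and generation in $\SL(\mathbb Z/p\mathbb Z)$}, Ann. of Math. 167 (2008).
\bibitem{Ka} N. M. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Princeton University Press, 1988.
\bibitem{KLM} P. Keevash, N. Lifshitz, D. Minzer, \emph{On the largest product-free subsets of the alternating groups}, Invent. Math. 237 (2024).
\bibitem{KMP} P. Kravchuk, D. Maz\'a\v c, S. Pal, \emph{Automorphic spectra and the conformal bootstrap}, Comm. Amer. Math. Soc. 4 (2024).
\bibitem{Le} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.
\bibitem{MX} C. Miao, R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.
\bibitem{NP} N. Nikolov, L. Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011).
\bibitem{PRRW} G. Petridis, O. Roche-Newton, M. Rudnev, A. Warren, \emph{An energy bound in the affine group}, Int. Math. Res. Not. (2022).
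\bibitem{RS} M. Rudnev, I. D. Shkredov, \emph{On growth rate in $\SL(\F_p)$, the affine group and sum-product type implications}, arXiv preprint, December 2018.
\bibitem{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem{Yu} H.-H. H. Yu, \emph{Two proofs and a tight Szemer\'edi--Trotter theorem}, arXiv:2610.10649.
\end{thebibliography}
\end{document}
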